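\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\TV}{TV}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\begin{document}
\title{An isoperimetric inequality for arbitrary sets of transpositions in the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constant factors, the whole edge-isoperimetric profile of every Cayley graph of $S_n$ generated by transpositions. Call a set of permutations a \emph{Young set} if it is a Young subgroup, or is obtained from one by imposing a single condition of the form $\sigma(K)\subset I$. We show that for any set of transpositions (with any weights), any non-empty $A\subset S_n$ and any $0<\eta\le 1$, there is a Young set $Y$ with
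$$|Y|\le(1+\eta)|A|\qquad\text{and}\qquad \frac{|\partial Y|}{|Y|}\le\frac{C}{\eta}\cdot\frac{|\partial A|}{|A|},$$
where $C$ is an absolute constant. (The dependence on $\eta$ is best possible.) As an example, if the transpositions are the edges of a $d$-dimensional grid, then for every $k=pn!\le n!/2$, the least edge-boundary of a $k$-element set is $\Theta_d\big(kn^{1-1/d}(p^{-1/(dn)}-1)\big)$. The case $d=1$ is the permutahedron.
\end{abstract}

\section{Introduction}
The \emph{edge-boundary} $\partial A$ of a set $A$ of vertices in a graph consists of the edges with exactly one end in $A$. The edge-isoperimetric problem is to say how small it can be, given $|A|$. For a Cayley graph, one hopes that the best sets have an algebraic description. The model example is the cube $\mathbb{Z}_2^n$. There, Harper's theorem \cite{harper} gives $|\partial A|\ge|A|\log_2(2^n/|A|)$, with equality for the subgroups spanned by some of the generators.

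This paper is about the symmetric group. Given a graph $G$ on $\{1,\ldots,n\}$, let $\Gamma_G$ be the Cayley graph on $S_n$ in which $\sigma$ is joined to $(u\,v)\sigma$ for each edge $uv$ of $G$. We think of $\sigma(i)$ as the position of a particle labelled $i$, so that a step in $\Gamma_G$ exchanges the particles at the ends of an edge of $G$. The complete graph gives the \emph{transposition graph}, a path gives the \emph{permutahedron}, and a matching gives a disjoint union of cubes. The random walk on $\Gamma_G$ is the interchange process on $G$.

The transposition graph has received the most attention. Ben Efraim conjectured that its optimal sets are the initial segments of the lexicographic order. For multiples of $(n-1)!$ this follows from the work of Diaconis and Shahshahani \cite{ds}, and Ellis, Filmus and Friedgut \cite{eff} proved it for size $(n-t)!$ when $n$ is large in terms of $t$. Logarithmic Sobolev inequalities give the right order of magnitude for small sets (see Lee and Yau \cite{ly} and Salez \cite{salez}). Atzmon, Ellis and Kogan \cite{aek} found the order of magnitude for conjugation-invariant sets: if such a set has measure $p\le 1/2$, then
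\begin{equation}\label{eq:aek}
|\partial A|\ge c\cdot\frac{\log_2(1/p)}{\log_2\log_2(2/p)}\cdot n\cdot|A|.
\end{equation}

These arguments use the full symmetry of the complete graph. For a general $G$, the main tools are spectral. Caputo, Liggett and Richthammer \cite{clr} proved Aldous' conjecture that $\Gamma_G$ and $G$ have the same spectral gap, and Alon and Kozma \cite{ak} compared the Laplacian of $\Gamma_G$ with that of the transposition graph. Such results yield isoperimetric inequalities, as in \cite{am}, but these can be far from sharp. Consider the permutahedron, whose isoperimetric problem is raised in Harper's monograph \cite{harperbook}. Collares, Doolittle and Erde \cite{cde} obtained an essentially optimal bound for its sets of size up to about $2^{n/2}$. For general sets with $|A|\le n!/2$, they obtained $|\partial A|=\Omega(|A|/n^2)$ from the spectral gap, and we shall see that this is too small by a factor of order at least $n$.

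We treat all graphs $G$ and all sizes together. We allow $G$ to carry arbitrary weights $w_{uv}\ge0$. Each edge of $\Gamma_G$ inherits the weight of its transposition, and $|\partial A|$ denotes the total weight of the boundary. For non-empty $A\subset S_n$, put
$$\Phi(A)=|\partial A|/|A|.$$
We write $w(I,J)$ for the total weight between disjoint sets $I$ and $J$ in $G$. If $\cP$ is a partition of the vertices of $G$, then $w(\cP)$ is the total weight of the pairs that it separates.

\begin{definition}
The \emph{Young subgroup} of $\cP$ is $S_{\cP}=\{\sigma\in S_n:\sigma(B)=B\text{ for all }B\in\cP\}$. A \emph{Young set} is either a Young subgroup, or a set
$$Y=\{\sigma\in S_{\cP}:\ \sigma(K)\subset I\},$$
where $B\in\cP$, $\emptyset\ne K\subset I\subset B$ and $|I|\le|B|/2$.
\end{definition}

The size and boundary of a Young set can be read off from $G$. We have $|S_{\cP}|=\prod_{B\in\cP}|B|!$ and $\Phi(S_{\cP})=w(\cP)$. For $Y$ as above, each vertex of $I$ holds a particle of $K$ in a fraction $|K|/|I|$ of the elements of $Y$, so
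\begin{equation}\label{eq:young}
\Phi(Y)=w(\cP)+|K|\cdot\frac{w(I,B\setminus I)}{|I|},\qquad
\frac{|Y|}{|S_{\cP}|}=\prod_{j=0}^{|K|-1}\frac{|I|-j}{|B|-j}\le\left(\frac{|I|}{|B|}\right)^{|K|}.
\end{equation}
Our main result says that no set does much better than these.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a weighted graph on $\{1,\ldots,n\}$, let $A\subset S_n$ be non-empty, and let $0<\eta\le1$. Then there is a Young set $Y$ such that
$$|Y|\le(1+\eta)|A|\qquad\text{and}\qquad\Phi(Y)\le\frac C\eta\,\Phi(A).$$
\end{theorem}

Let $\varphi(k)=\min\{\Phi(A):0<|A|\le k\}$ be the isoperimetric profile of $\Gamma_G$, and let $\varphi^*(k)$ be the same minimum taken over Young sets only. Theorem \ref{thm:main} says that
$$\frac\eta C\,\varphi^*\big((1+\eta)k\big)\le\varphi(k)\le\varphi^*(k)\qquad\text{for all }k\ge1.$$
By (\ref{eq:young}), this reduces the profile of a graph on $n!$ vertices to a partitioning problem in a graph on $n$ vertices.

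The profile can jump sharply at the order of a Young subgroup. This is why it matters that Theorem \ref{thm:main} loses only a factor $1+\eta$ in size. It is also why some such loss is needed.

\begin{claim}
The factor $1/\eta$ in Theorem \ref{thm:main} is of the best possible order, even for connected unweighted graphs.
\end{claim}
\begin{proof}[Proof of claim.]
Let $G$ be a clique on $\{1,\ldots,m\}$ with a pendant vertex $n=m+1$. Let $A=\{\sigma:\sigma(n)=n,\ \sigma(1)\ne1\}$ and $\eta=1/m$. Then $\Phi(A)=2$ and $(1+\eta)|A|<m!$. If a Young set $Y$ has fewer than $m!$ elements, then $\cP$ or $I$ must split the clique, and (\ref{eq:young}) gives $\Phi(Y)\ge(m-1)/4$.
\end{proof}

Young subgroups alone would not suffice either. If $G$ is a path, then every proper Young subgroup has $\Phi\ge1$, whereas confining one particle to half of the path gives $\Phi=O(1/n)$.

Since the constant in Theorem \ref{thm:main} does not depend on the weights, there is a dual statement which does not mention $G$. Define the (relative) \emph{influence} of the transposition $(u\,v)$ on $A$ by
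$$\Inf_{uv}(A)=\frac{|\{\sigma\in A:(u\,v)\sigma\notin A\}|}{|A|},$$
so that $\Phi(A)=\sum_{u<v}w_{uv}\Inf_{uv}(A)$.

\begin{corollary}\label{cor:inf}
For every non-empty $A\subset S_n$ there is a random Young set $Y$, always of size at most $\frac32|A|$, such that $\E\Inf_{uv}(Y)\le 2C\Inf_{uv}(A)$ for all $u\neq v$.
\end{corollary}
\begin{proof}
Otherwise, the convex hull of the influence vectors of these Young sets can be strictly separated from $\{z:z_{uv}\le 2C\Inf_{uv}(A)\ \forall u,v\}$. The separating functional has non-negative coefficients. Using them as weights contradicts Theorem \ref{thm:main} with $\eta=1/2$.
\end{proof}

For sets of one prescribed size $k\le n!/2$, a greedy construction (see Appendix) gives
\begin{equation}\label{eq:sandwich}
k\varphi(k)\le\min_{|A|=k}|\partial A|\le2\sum_{j=1}^k\varphi(j).
\end{equation}
So whenever the profile varies slowly, we obtain the order of the minimum at every size. We work out one family of examples in the Appendix.

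\begin{corollary}\label{cor:grid}
Let $G$ be the grid $\{1,\ldots,m\}^d$, where $m\ge2$ and $n=m^d$. If $1\le k\le n!/2$ and $p=k/n!$, then
$$\min_{|A|=k}|\partial A|=\Theta_d\Big(k\,n^{1-1/d}\big(p^{-1/(dn)}-1\big)\Big).$$
In particular, the minimum in the permutahedron is $\Theta\big(k(p^{-1/n}-1)\big)$.
\end{corollary}

This lets us measure the cost of symmetry outside the transposition graph. All transpositions have the same influence on a conjugation-invariant set, so (\ref{eq:aek}) transfers to every $G$. In the permutahedron, for $e^{-n}\le p\le1/2$, we find that conjugation-invariance multiplies the least boundary by $\Omega(n/\log_2\log_2(2/p))$. For constant $p$ this is a factor of order $n$, while in the transposition graph it is only a constant \cite{aek}.

Our proof uses entropy and metric geometry rather than eigenvalues. Given $A$, we choose a partition $\cP$ which trades $w(\cP)$ against $\ln|S_{\cP}|$ optimally. Refining $\cP$ does not help, so each of its blocks expands well in $G$. We lift this expansion from the blocks to $S_{\cP}$ (Proposition \ref{prop:lift}), and deduce that most of $A$ lies in few cosets of $S_{\cP}$. From any set lying in few cosets, we then construct a new partition (Lemma \ref{lemma:round}). It would beat $\cP$, unless the theorem holds for $A$. This last step is what avoids a loss in size.

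The proof of Proposition \ref{prop:lift} exposes one particle at a time, as in the martingale method of \cite{ly}. For independent particles, the corresponding induction on the coordinates is well known (see Tillich \cite{tillich}). The difficulty here is that the exposed particles occupy vertices of $G$, and the remaining vertices may induce a very poorly connected graph. We overcome this by comparing a metric space with a random subset of itself (Lemma \ref{lemma:sample}). That comparison adapts the random radii of C\u{a}linescu, Karloff and Rabani \cite{ckr}, the Lipschitz extension method of Lee and Naor \cite{ln}, and Dudley's multiscale bound for empirical measures \cite{dudley}.

\subsection*{Notation and background}
\subsubsection*{Notation}
We write $[n]=\{1,\ldots,n\}$ and $x^+=\max\{x,0\}$, and we assume that $n\ge2$. From now on, $c$ and $C$ denote positive absolute constants which may change from line to line. Finite sets carry the uniform measure unless we say otherwise. If $f$ is a function on permutations, then $f^{uv}(\sigma)=f((u\,v)\sigma)$. Note that right multiplication by any permutation is an automorphism of $\Gamma_G$. By a \emph{coset} of $S_{\cP}$ we mean a set $S_{\cP}\sigma$. Specifying a coset is the same as specifying the block of $\cP$ in which each particle lies.

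\subsubsection*{Background}
We write $\HH$ for Shannon entropy, with natural logarithms. We use the chain rule, the fact that conditioning does not increase entropy, and the bound
\begin{equation}\label{eq:multinomial}
\ln\frac{m!}{m_1!\cdots m_r!}\le\sum_{i=1}^rm_i\ln\frac m{m_i}\qquad(m=m_1+\cdots+m_r).
\end{equation}
For a positive function $f$, let $\Ent(f)=\E[f\ln(f/\E f)]$. The following properties are standard (see \cite{ledoux}).

\begin{fact}\label{fact:ent}
(i) If $f_0=\E f,f_1,\ldots,f_n=f$ is a martingale with respect to $(\mathcal F_j)$, then $\Ent(f)=\sum_{j<n}\E\Ent(f_{j+1}\mid\mathcal F_j)$.

(ii) On a product space, $\Ent(f)\le\sum_i\E\Ent_i(f)$, where $\Ent_i$ is taken in the $i$th coordinate with the other coordinates fixed.
\end{fact}

We also need correlated sampling, in the form due to Kleinberg and Tardos \cite{kt}. Here $\TV$ denotes total variation distance.

\begin{fact}\label{fact:kt}
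Let $q_1,\ldots,q_n$ be probability distributions on a finite set $\Omega$. Then there are jointly distributed $\omega_1,\ldots,\omega_n$ such that $\omega_u$ has law $q_u$, and $\PP(\omega_u\ne\omega_v)\le2\TV(q_u,q_v)$ for all $u,v$.
\end{fact}

(Take independent uniform points $(\xi_j,y_j)$ of $\Omega\times[0,1]$, and let $\omega_u$ be the first $\xi_j$ with $y_j\le q_u(\xi_j)$.)

Finally, for probability measures $\mu,\mu'$ on a finite metric space $(X,d)$, the \emph{transportation distance} $W(\mu,\mu')$ is the least value of $\E\,d(x,x')$ over all couplings $(x,x')$ of $\mu$ and $\mu'$. It satisfies the triangle inequality.

\section{Proof of Theorem \ref{thm:main}}
We need two ingredients. The first is proved in Section \ref{sec:lift}. For a partition $\cP$, let $\Phi_{\cP}(A)$ be the sum of $w_{uv}\Inf_{uv}(A)$ over the pairs $\{u,v\}$ which lie inside a block of $\cP$.

\begin{proposition}\label{prop:lift}
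Let $L\ge1$ and $\rho\ge0$. Suppose that
\begin{equation}\label{eq:hyp}
\frac{w(I,B\setminus I)}{|I|}\ge\rho\min\left\{L,\ \ln\frac{|B|}{|I|}\right\}
\end{equation}
whenever $I\subset B\in\cP$ and $0<|I|\le|B|/2$. Then every non-empty $A\subset S_{\cP}$ satisfies
$$\Phi_{\cP}(A)\ge c\rho\min\left\{L,\ \ln\frac{|S_{\cP}|}{|A|}\right\}.$$
\end{proposition}

The second ingredient turns a set which lies in few cosets into a partition. Its proof finds a good conditioning by means of the chain rule, a device familiar from correlation rounding \cite{rt}.

\begin{lemma}\label{lemma:round}
Suppose that a non-empty set $A\subset S_n$ meets exactly $M$ cosets of $S_{\cP}$. Then there is a random partition $\cQ$ of $[n]$ such that
$$\E\,w(\cQ)\le2\Phi(A)+\tfrac14w(\cP)\qquad\text{and}\qquad\E\ln\frac{|S_{\cQ}|}{|S_{\cQ}\cap S_{\cP}|}\le8\ln M.$$
\end{lemma}
\begin{proof}
Let $\sigma$ be uniform in $A$, and let $\iota=(i_1,\ldots,i_n)$ be an independent uniform ordering of the particles. Write $\cP(u)$ for the block containing $u$, and put $Z_j=\cP(\sigma(i_j))$. Given $\iota$, the sequence $(Z_1,\ldots,Z_n)$ takes $M$ values. Hence
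$$\sum_{s=0}^{n-1}\HH(Z_{s+1}\mid\iota,Z_1,\ldots,Z_s)\le\ln M.$$
There are at least $n/8$ integers $s$ with $0\le s\le(n-1)/8$. Fix one of them for which the summand is at most $8(\ln M)/n$. Put
$$\omega=(\iota,Z_1,\ldots,Z_s),\qquad U=\sigma(i_{s+1}).$$
Then $U$ is uniform on $[n]$ and independent of $\sigma$, and
\begin{equation}\label{eq:pinned}
\HH(\cP(U)\mid\omega)\le\frac{8\ln M}n.
\end{equation}

Let $q_u$ be the law of $\omega$ given $U=u$. Under this conditioning, $(\iota,\sigma)$ is uniform on a set $\Omega_u$ whose size does not depend on $u$. For $v\neq u$, consider the injection $(\iota,\sigma)\mapsto(\iota,(u\,v)\sigma)$. It sends all but a fraction $\Inf_{uv}(A)$ of $\Omega_u$ into $\Omega_v$. It changes $\omega$ only if $\cP(u)\ne\cP(v)$ and the particle at $v$ is one of $i_1,\ldots,i_s$. The latter event has probability $s/(n-1)\le1/8$. Therefore
$$\TV(q_u,q_v)\le\Inf_{uv}(A)+\tfrac18\cdot1_{\cP(u)\ne\cP(v)}.$$
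Take $\omega_1,\ldots,\omega_n$ as in Fact \ref{fact:kt}, independently of $U$. Let $\cQ$ be the partition in which $u$ and $v$ share a block if and only if $\omega_u=\omega_v$. The bound on $\E\,w(\cQ)$ follows at once.

The index $|S_{\cQ}|/|S_{\cQ}\cap S_{\cP}|$ is a product of multinomial coefficients, one for each block of $\cQ$. Applying (\ref{eq:multinomial}) to each gives
$$\E\ln\frac{|S_{\cQ}|}{|S_{\cQ}\cap S_{\cP}|}\le n\,\HH\big(\cP(U)\mid\omega_U,(\omega_u)_{u\in[n]}\big)\le n\,\HH(\cP(U)\mid\omega_U).$$
The pair $(U,\omega_U)$ has the same law as $(U,\omega)$, so (\ref{eq:pinned}) completes the proof.
\end{proof}

We now prove Theorem \ref{thm:main}. Put
$$\phi=\Phi(A),\qquad\phi^*=\varphi^*\big((1+\eta)|A|\big).$$
(The trivial subgroup is a Young set, so $\phi^*$ is well defined.) We must show that $\phi^*\le C\phi/\eta$, and we may assume that $\phi^*>0$. For a partition $\cQ$, define
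$$\lambda(\cQ)=\ln\frac{|S_{\cQ}|}{|A|}.$$
If $w(\cQ)<\phi^*$, then $\lambda(\cQ)>\ln(1+\eta)\ge\eta/2$, by the definition of $\phi^*$.

Among the partitions with $w(\cP)<\phi^*/2$, which include the partition with one block, choose $\cP$ to minimize
$$\beta=\frac{\lambda(\cP)}{\phi^*/2-w(\cP)}.$$
Write $\lambda=\lambda(\cP)$, and put
$$R=\beta\phi^*/2=\lambda+\beta w(\cP).$$
Thus $\beta>0$ and $R\ge\lambda\ge\eta/2$. For \emph{every} partition $\cQ$ we have
\begin{equation}\label{eq:optimal}
\lambda(\cQ)^++\beta w(\cQ)\ge R.
\end{equation}
Indeed, this is trivial if $w(\cQ)\ge\phi^*/2$, and otherwise it is the minimality of $\beta$.

\begin{claim}\label{claim:blocks}
The partition $\cP$ satisfies (\ref{eq:hyp}) with $L=\max\{R,1\}$ and $\rho=\phi^*/(4L)$.
\end{claim}
\begin{proof}[Proof of claim.]
Let $I\subset B\in\cP$ with $0<|I|\le|B|/2$. Put $\gamma=w(I,B\setminus I)/|I|$ and $b=\ln(|B|/|I|)$.

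Suppose first that $|I|b\le\lambda$. Form $\cQ$ by splitting $B$ into $I$ and $B\setminus I$. Since $\ln\binom{|B|}{|I|}\ge|I|b$, we have $\lambda(\cQ)^+\le\lambda-|I|b$. Also $w(\cQ)=w(\cP)+|I|\gamma$. So (\ref{eq:optimal}) gives $\beta\gamma\ge b$.

Suppose instead that $|I|b>\lambda$. Then we can choose $K\subset I$ with $|K|=\lceil\lambda/b\rceil$. By (\ref{eq:young}), the resulting Young set has size at most $|A|$, so $w(\cP)+|K|\gamma\ge\phi^*$. It follows that $|K|\gamma\ge\phi^*/2=R/\beta$. Since $|K|\le R/b+1$, we get $\beta\gamma\ge Rb/(R+b)$.

In both cases,
$$\gamma\ge\frac{\min\{R,b\}}{2\beta}=\frac{\phi^*}4\min\{1,b/R\}\ge\frac{\phi^*}{4L}\min\{L,b\}.\qedhere$$
\end{proof}

For $\sigma\in A$, define
$$D(\sigma)=\ln\frac{|S_{\cP}|}{|A\cap S_{\cP}\sigma|}.$$
Apply Proposition \ref{prop:lift} to the part of $A$ in each coset, translated into $S_{\cP}$. Summing over the cosets gives
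$$\phi\ge\Phi_{\cP}(A)\ge\frac{c\phi^*}L\cdot\E_{\sigma\in A}\min\{L,D(\sigma)\}.$$
Let $\epsilon=1/24$, and let $A'=\{\sigma\in A:D(\sigma)\le\epsilon R\}$. If $|A'|<(1-\epsilon)|A|$, then
$$\phi\ge c\epsilon^2\phi^*R/L\ge c\epsilon^2\phi^*\eta/2,$$
and we are done. So assume that $|A'|\ge(1-\epsilon)|A|$.

Let $M$ be the number of cosets which meet $A'$. Each of them contains at least $e^{-\epsilon R}|S_{\cP}|=e^{\lambda-\epsilon R}|A|$ elements of $A$. Hence
\begin{equation}\label{eq:few}
\lambda+\ln M\le\epsilon R.
\end{equation}
An edge between $A'$ and $A\setminus A'$ joins two different cosets, so these edges have total weight at most $w(\cP)|A\setminus A'|$. Every other edge of $\partial A'$ belongs to $\partial A$. Therefore
\begin{equation}\label{eq:pruned}
\Phi(A')\le\frac{\phi+\epsilon w(\cP)}{1-\epsilon}\le2\phi+2\epsilon w(\cP).
\end{equation}

Let $\cQ$ be the random partition obtained by applying Lemma \ref{lemma:round} to $A'$. Since $\lambda\ge0$, we always have
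$$\lambda(\cQ)^+\le\lambda+\ln\frac{|S_{\cQ}|}{|S_{\cQ}\cap S_{\cP}|}.$$
Take expectations in (\ref{eq:optimal}), and use (\ref{eq:few}), (\ref{eq:pruned}) and $\beta w(\cP)\le R$. We obtain
\begin{align*}
R&\le\lambda+8\ln M+4\beta\phi+\left(4\epsilon+\tfrac14\right)\beta w(\cP)\\
&\le\left(12\epsilon+\tfrac14\right)R+4\beta\phi\\
&=\tfrac34R+8R\phi/\phi^*.
\end{align*}
Thus $\phi^*\le32\phi$, which proves Theorem \ref{thm:main}.

\section{Proof of Proposition \ref{prop:lift}}\label{sec:lift}
Fix $L\ge1$. Define $\psi(x)=x\min\{L,\ln(1/x)\}$ for $0<x\le1$, and $\psi(0)=0$. This function is concave, its slope is always at least $-1$, and $\psi(1)=0$. For a real function $g$ on a finite set, define
$$N(g)=\int_{-\infty}^\infty\psi\big(\PP(g>s)\big)\,ds.$$
Note that $N(ag)=aN(g)$ for $a\ge0$. If $g=(g_1,\ldots,g_m)$ is vector-valued, let $N(g)=\sum_iN(g_i)$. All vector spaces below are finite-dimensional and carry the $\ell_1$-norm $\|\cdot\|$. For a finite metric space $X$, put
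$$\Lambda(X)=\sup\{N(g):\ g\text{ is a $1$-Lipschitz vector-valued function on }X\}.$$
The next lemma is proved in Section \ref{sec:sample}.

\begin{lemma}\label{lemma:sample}
Let $X$ be a metric space with $n$ points, and let $T$ be a uniformly random subset of $X$ of size $t\ge1$. Then
$$\E\,\Lambda(T)\le C\sqrt{n/t}\;\Lambda(X).$$
\end{lemma}

The functional $N$ controls entropy:
\begin{equation}\label{eq:entN}
\Ent(g)\le N(g)\qquad\text{whenever }e^{-L}\le g\le1.
\end{equation}
To see this, let $\xi=\ln(g/\E g)$, so that $\xi\le L$ and $\E e^\xi=1$. By Jensen's inequality, $\E[\xi1_J]\le\psi(\PP(J))$ for every event $J$. Now use $\Ent(g)=\int_0^\infty\E[\xi1_{g>s}]\,ds$.

We first prove a functional inequality for one block.

\begin{claim}\label{claim:functional}
Suppose that (\ref{eq:hyp}) holds for $B=[n]$. Then every $f:S_n\to[e^{-L},1]$ satisfies
$$\rho\Ent(f)\le C\sum_{u<v}w_{uv}\,\E|f-f^{uv}|.$$
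\end{claim}
\begin{proof}[Proof of claim.]
Let $\delta(u,v)=\E|f-f^{uv}|$, and fix $\tau>0$. Let $X=([n],d)$, where $d$ is the shortest-path metric on the complete graph with edge lengths $\delta(u,v)+\tau$. Given a path from $u$ to $v$, we can write $(u\,v)$ as a product of the transpositions along the path, using each at most twice. So the triangle inequality gives
\begin{equation}\label{eq:metric}
\tfrac12\delta(u,v)\le d(u,v)\le\delta(u,v)+\tau.
\end{equation}

Let $\sigma$ be uniform in $S_n$, and let $(i_1,\ldots,i_n)$ be an independent uniform ordering of the particles. Fix $t\in[n]$. Let $\omega$ record the ordering and the positions $\sigma(i_1),\ldots,\sigma(i_{n-t})$. Let $T$ be the set of the remaining $t$ positions, and let $U=\sigma(i_{n-t+1})$. Given $\omega$, the position $U$ is uniform on $T$. Define
$$F_\omega(u)=\E[f(\sigma)\mid\omega,\ U=u]\qquad(u\in T),$$
and let $E_t=\E\Ent(F_\omega)$. By Fact \ref{fact:ent}(i), $\Ent(f)=\sum_{t=1}^nE_t$.

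For each value of $T$, define a vector-valued function on $T$ by
$$h_T(u)=\big(\PP(\omega\mid T)\,F_\omega(u)\big)_\omega.$$
If $u,v\in T$, then left multiplication by $(u\,v)$ preserves $\omega$ and exchanges the events $U=u$ and $U=v$. Hence
$$\|h_T(u)-h_T(v)\|\le\E\big[\,|f(\sigma)-f^{uv}(\sigma)|\ \big|\ T,\ U=u\,\big].$$
Because the ordering is random, the sequence $(\sigma(i_1),\ldots,\sigma(i_n))$ is independent of $\sigma$. This sequence determines $T$ and $U$. So the right-hand side is exactly $\delta(u,v)$, and $h_T$ is $2$-Lipschitz by (\ref{eq:metric}).

The set $T$ is a uniformly random $t$-subset of $[n]$. By (\ref{eq:entN}) and Lemma \ref{lemma:sample},
$$E_t\le\E\,N(h_T)\le2\,\E\,\Lambda(T)\le C\sqrt{n/t}\;\Lambda(X).$$
Summing over $t$ gives
\begin{equation}\label{eq:entLambda}
\Ent(f)\le Cn\Lambda(X).
\end{equation}

If $x\ge1/2$, then $\psi(x)\le1-x\le2\psi(1-x)$. So (\ref{eq:hyp}) implies that $\rho n\psi(|I|/n)\le2w(I,[n]\setminus I)$ for all $I\subset[n]$. Let $g$ be $1$-Lipschitz on $X$. Integrating over the level sets of each coordinate of $g$, we get
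$$\rho nN(g)\le2\sum_{u<v}w_{uv}\|g(u)-g(v)\|\le2\sum_{u<v}w_{uv}(\delta(u,v)+\tau).$$
Take the supremum over $g$, use (\ref{eq:entLambda}), and let $\tau\to0$.
\end{proof}

Now let $\cP$ and $A$ be as in the proposition. Put $a=|A|/|S_{\cP}|$, and define $f=\max\{1_A,e^{-L}\}$ on $S_{\cP}$. The group $S_{\cP}$ is the product of the symmetric groups on the blocks. So Fact \ref{fact:ent}(ii), together with Claim \ref{claim:functional} in each block, gives
$$\rho\Ent(f)\le Ca\,\Phi_{\cP}(A).$$
It remains to check that $\Ent(f)\ge ca\min\{L,\ln(1/a)\}$. Let $m=\E f=a+(1-a)e^{-L}$, and write
$$\Ent(f)=\E\big[f\ln(f/m)-f+m\big].$$
The expression in brackets is non-negative everywhere.

If $a\le1/2$, then $m\le0.7$ and $m\le2\max\{a,e^{-L}\}$. On $A$, the expression equals
$$\ln(1/m)-1+m\ge c\ln(1/m)\ge c\min\{L,\ln(1/a)\},$$
as required. If $a>1/2$, then $m>1/2$. Off $A$, the expression equals $m(x\ln x-x+1)$ with $x=e^{-L}/m\le2/e$, so it is at least $c$. Hence $\Ent(f)\ge c(1-a)\ge ca\ln(1/a)$. This proves Proposition \ref{prop:lift}.

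\section{Proof of Lemma \ref{lemma:sample}}\label{sec:sample}
We shall extend a Lipschitz function from $T$ to $X$, and show that $N$ does not decrease much. Write $\Lambda=\Lambda(X)$ and $L_n=\min\{L,\ln(en)\}$. We begin with a smoothing construction, which will be used twice.

\begin{claim}\label{claim:smooth}
Let $r:X\to[0,\infty)$ be $1$-Lipschitz, and let $\nu(u)=|\{z:d(u,z)<r(u)\}|$. There are probability vectors $\pi_u$ on $X$, supported on $\{z:d(u,z)\le r(u)/4\}$, such that
$$r(u)\|\pi_u-\pi_v\|\le C\ln(2+\nu(u))\,d(u,v)\qquad\text{for all }u,v\in X.$$
\end{claim}
\begin{proof}[Proof of claim.]
Let $B_\theta(u)=\{z:d(u,z)\le\theta r(u)\}$. Define $\pi_u$ to be the average, over $\theta\in[1/8,1/4]$, of the uniform distribution on $B_\theta(u)$. We may assume that $r(u)>0$ and that $\alpha=2d(u,v)/r(u)\le1/8$, since otherwise the bound is trivial. Both $B_\theta(u)$ and $B_\theta(v)$ contain $B_{\theta-\alpha}(u)$ and are contained in $B_{\theta+\alpha}(u)$. So the $\ell_1$-distance between their uniform distributions is at most
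$$2\left(1-\frac{|B_{\theta-\alpha}(u)|}{|B_{\theta+\alpha}(u)|}\right)\le2\ln|B_{\theta+\alpha}(u)|-2\ln|B_{\theta-\alpha}(u)|.$$
The average over $\theta$ telescopes, and is at most $32\alpha\ln|B_{3/8}(u)|\le32\alpha\ln\nu(u)$.
\end{proof}

For an integer $1\le k\le n/2$, let $r_k(u)$ be the least radius at which the closed ball around $u$ has more than $k$ points. The function $r_k$ is positive and $1$-Lipschitz. Let $\bar r_k$ be its average over $X$.

\begin{claim}\label{claim:radii}
We have $L_n\bar r_k\le C\ln^2(ek)\,\Lambda$.
\end{claim}
\begin{proof}[Proof of claim.]
Apply Claim \ref{claim:smooth} with $r=r_k$, so that $\nu\le k$. The function $g(u)=r_k(u)\pi_u$ has Lipschitz constant at most $C\ln(ek)$. If its coordinate $g_z$ is non-zero at $u$, then $d(u,z)\le r_k(u)/4$, and hence $d(u,z)<r_k(z)$. So each coordinate is supported on at most $k$ points. It follows that
$$C\ln(ek)\,\Lambda\ge N(g)\ge\min\{L,\ln(n/k)\}\sum_z\E g_z=\min\{L,\ln(n/k)\}\,\bar r_k.$$
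Finally, $\ln(en)=\ln(ek)+\ln(n/k)$ and $n/k\ge2$, so $L_n\le C\ln(ek)\min\{L,\ln(n/k)\}$.
\end{proof}

Let $W_T$ be the transportation distance between the uniform measures on $T$ and on $X$.

\begin{claim}\label{claim:transport}
We have $L_n\,\E W_T\le C\sqrt{n/t}\;\Lambda$.
\end{claim}
\begin{proof}[Proof of claim.]
Given $k$, we divide $X$ into \emph{$k$-cells} as follows. Go through the points in increasing order of $r_k$, and declare $u$ a centre if no earlier centre is at distance at most $2r_k(u)$ from it. Then assign each point to a nearest centre. Every point $u$ is within $2r_k(u)$ of its centre. Distinct centres $y,y'$ satisfy $d(y,y')>2\max\{r_k(y),r_k(y')\}$, so the cell of $y$ contains the closed ball of radius $r_k(y)$ around $y$. Thus every cell has more than $k$ points.

Put $k_0=1$ and $k_j=\min\{2^{j-1},\lfloor n/2\rfloor\}$ for $1\le j\le J$, where $J\ge1$ is least such that $k_J=\lfloor n/2\rfloor$. Let $\mu_0$ be uniform on $T$. Obtain $\mu_j$ from $\mu_{j-1}$ by spreading the mass of each $k_j$-cell evenly over that cell. There is only one $k_J$-cell, so $\mu_J$ is uniform on $X$. Moving the surplus mass in each cell through its centre shows that
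\begin{equation}\label{eq:step}
W(\mu_{j-1},\mu_j)\le\sum_u2r_{k_j}(u)\,|\mu_{j-1}(u)-\mu_j(u)|.
\end{equation}

The map $\mu_0\mapsto\mu_j$ is given by a doubly stochastic matrix which does not depend on $T$, and whose entries are at most $1/k_j$. So $\mu_j(u)=\frac1t\sum_{z\in T}a_z$ for a fixed probability vector $a$ with entries at most $1/k_j$. This random variable has mean $1/n$. The events $z\in T$ are negatively correlated, so its variance is at most $\frac1{tn}\sum_za_z^2\le\frac1{tnk_j}$. Since $k_{j-1}\ge k_j/2$, we deduce that
$$\E|\mu_{j-1}(u)-\mu_j(u)|\le\frac Cn\sqrt{\frac n{tk_j}}.$$
Summing (\ref{eq:step}) over $j$ and using Claim \ref{claim:radii}, we obtain
$$L_n\,\E W_T\le C\sqrt{n/t}\;\Lambda\sum_{j=1}^J\frac{\ln^2(ek_j)}{\sqrt{k_j}}\le C\sqrt{n/t}\;\Lambda.\qedhere$$
\end{proof}

Now choose, for each $T$, any $1$-Lipschitz vector-valued function $h_T$ on $T$. Apply Claim \ref{claim:smooth} with $r(u)=d(u,T)$. Let $z^*$ denote a point of $T$ nearest to $z$, and define
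$$g_T(u)=\sum_z\pi_u(z)\,h_T(z^*)\qquad(u\in X).$$
If $\pi_u(z)>0$, then $d(u,z^*)\le2r(u)$. Hence
\begin{equation}\label{eq:close}
\|g_T(u)-h_T(x)\|\le3d(u,x)\qquad\text{for all }u\in X,\ x\in T.
\end{equation}

Let $u,v\in X$, and say $r(u)\ge r(v)$. If $d(u,v)\ge r(u)$, then $\|g_T(u)-g_T(v)\|\le5d(u,v)$. Otherwise, $\|h_T(z^*)-h_T(u^*)\|\le4r(u)$ for every $z$ in the support of $\pi_u$ or $\pi_v$, and so $\|g_T(u)-g_T(v)\|\le4r(u)\|\pi_u-\pi_v\|$. In all cases,
$$\|g_T(u)-g_T(v)\|\le C\big(\ln(2+\nu(u))+\ln(2+\nu(v))\big)\,d(u,v).$$
List the points of $X$ in order of distance from $u$. Then $\nu(u)$ is at most the number of points which precede the first point of $T$, so $\E\,\nu(u)\le n/t$. By Jensen's inequality,
$$\E\|g_T(u)-g_T(v)\|\le C\sqrt{n/t}\;d(u,v).$$
In other words, the function obtained by concatenating the vectors $\PP(T)g_T(u)$ over all $T$ has Lipschitz constant at most $C\sqrt{n/t}$. Therefore
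\begin{equation}\label{eq:extension}
\E\,N(g_T)\le C\sqrt{n/t}\;\Lambda.
\end{equation}

It remains to compare $N(h_T)$ with $N(g_T)$. If $a\in\{0\}\cup[1/n,1]$ and $b\in[0,1]$, then
$$\psi(a)-\psi(b)\le L_n|a-b|.$$
For $b\ge a$, this holds because the slope of $\psi$ is at least $-1$. For $b<a$, concavity gives $\psi(a)-\psi(b)\le(a-b)\psi(a)/a\le L_n(a-b)$. Fix $T$, and let $(x,u)$ be an optimal coupling of the uniform measures on $T$ and $X$. For corresponding coordinates $h$ of $h_T$ and $g$ of $g_T$, we get
$$N(h)-N(g)\le L_n\int_{-\infty}^\infty\big|\PP(h(x)>s)-\PP(g(u)>s)\big|\,ds\le L_n\,\E|h(x)-g(u)|.$$
Summing over the coordinates and using (\ref{eq:close}) yields
$$N(h_T)\le N(g_T)+3L_nW_T.$$
By (\ref{eq:extension}) and Claim \ref{claim:transport}, $\E\,N(h_T)\le C\sqrt{n/t}\,\Lambda$. The functions $h_T$ were arbitrary, so Lemma \ref{lemma:sample} follows.

\section{Conclusion}
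We have shown that Young sets attain the isoperimetric profile of every $\Gamma_G$, up to absolute constants. Because of these constants, our argument does not settle exact questions such as Ben Efraim's conjecture. Some constant loss is inherent in Theorem \ref{thm:main}: for the path on three vertices, $\Gamma_G$ is a hexagon, half of which has $\Phi=2/3$, while every Young set other than $S_3$ has $\Phi\ge1$. However, an exact statement may hold if size is measured on a logarithmic scale.

\begin{conjecture}
For every weighted graph $G$ on $[n]$ and every non-empty $A\subset S_n$,
$$\ln|A|+\Phi(A)\ge\min_{\cP}\big(\ln|S_{\cP}|+w(\cP)\big).$$
\end{conjecture}

For a matching with all weights equal to $\ln2$, this is the inequality for the cube quoted in the Introduction. It would also be interesting to find the order of $\min_{|A|=k}|\partial A|$ when the two sides of (\ref{eq:sandwich}) are far apart. There the answer can depend on the residue of $k$ modulo the order of a Young subgroup.

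\section{Appendix}
Here we prove (\ref{eq:sandwich}) and Corollary \ref{cor:grid}.

\begin{proof}[Proof of (\ref{eq:sandwich}).]
The lower bound is immediate. For the upper bound, build a set $A$ in stages, starting from the empty set. Suppose that $j=k-|A|>0$. Take $Y$ with $|Y|\le j$ and $\Phi(Y)=\varphi(j)$. Since $|A|\le n!/2$, some right translate of $Y$ has $y\ge|Y|/2$ elements outside $A$. Add this translate to $A$. The size stays at most $k$, and since $\varphi$ is non-increasing, the boundary grows by at most
$$|Y|\varphi(j)\le2\sum_{i=j-y+1}^j\varphi(i).$$
Summing over the stages gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:grid}.]
Define $F(x)=n^{1-1/d}(e^{x/(dn)}-1)$. Since $F'(x)/F(x)\le1/x+1/(dn)$ and $dn\ge2$, we have
\begin{equation}\label{eq:regular}
F(x+s)\le(1+s/x)\,e^{s/2}F(x)\qquad(x>0,\ s\ge0).
\end{equation}

We begin with the lower bound. The edge-isoperimetric inequality of Bollob\'as and Leader \cite{bl} implies that $w(J,J^c)\ge|J|^{1-1/d}$ for every subset $J$ of the grid with $0<|J|\le n/2$. Applying it to $J$ or to $J^c$ shows that, for all non-empty $J$,
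$$\frac{w(J,J^c)}{|J|}\ge n^{-1/d}\big((n/|J|)^{1/d}-1\big).$$
Let $Y$ be a Young set, taking $K=\emptyset$ if it is a subgroup. Put $x_i=\ln(n/|\cP(i)|)$ for $i\notin K$, and $x_i=\ln(en/|I|)$ for $i\in K$. By (\ref{eq:young}), (\ref{eq:multinomial}) and the bound $\prod_{j<|K|}(|I|-j)\ge(|I|/e)^{|K|}$, we have $\ln(n!/|Y|)\le\sum_ix_i$. So, by convexity,
\begin{align*}
F\big(\ln(n!/|Y|)\big)&\le\sum_{i=1}^nn^{-1/d}(e^{x_i/d}-1)\\
&\le\sum_{B\in\cP}w(B,B^c)+e|K|\frac{w(I,I^c)}{|I|}\ \le\ 5\Phi(Y),
\end{align*}
where the term involving $I$ is absent if $K=\emptyset$. Theorem \ref{thm:main} with $\eta=1/2$, followed by (\ref{eq:regular}), now gives
$$\varphi(k)\ge cF\big(\ln(1/p)-\ln(3/2)\big)\ge cF(\ln(1/p)).$$

For the upper bound, let $\ln2\le x\le\ln n!$. We find a Young set $Y$ with $|Y|\le e^{-x}n!$ and $\Phi(Y)=O_d(F(x))$. If $x\le(n/3)\ln2$, let $I$ consist of the first $\lfloor m/2\rfloor$ layers of the grid, and confine $\lceil x/\ln2\rceil$ particles to $I$. This gives $\Phi(Y)=O(x/m)=O_d(F(x))$. Otherwise, put $a=\max\{1,\lfloor me^{-(x/n+1)/d}\rfloor\}$, and let $\cP$ cut the grid after every $a$th layer in each direction. Either $S_{\cP}$ is trivial, or
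$$|S_{\cP}|\le a^{dn}\le(n/e)^ne^{-x}\le e^{-x}n!.$$
Moreover, $w(\cP)\le dn/a=O_d(F(x))$, so we may take $Y=S_{\cP}$.

Thus $\varphi(j)=O_d(F(\ln(n!/j)))$ for all $j\le k$. By (\ref{eq:sandwich}) and (\ref{eq:regular}),
$$\min_{|A|=k}|\partial A|=O_d\left(k\int_0^\infty F(\ln(1/p)+s)\,e^{-s}\,ds\right)=O_d\big(kF(\ln(1/p))\big).\qedhere$$
\end{proof}

\end{document}
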